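\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\hv}{\mathrm{heavy}}
\newcommand{\lt}{\mathrm{light}}

\title{A proof of Balog's conjecture on $A(A+A)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite set $A\subset\C$ satisfies
$$|A(A+A)|\geq |A|^2\exp\left(-O\left(\sqrt{\log|A|\log\log|A|}\right)\right).$$
This settles a conjecture of Balog, and the exponent $2$ is best possible. The proof shows that almost every translate of a given set expands all sets of comparable size under multiplication. In particular,
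$$|A(A+a)|\geq|A|^{2-o(1)}\qquad\text{and}\qquad|(A+a)(A+a)|\geq|A|^{2-o(1)}$$
for almost all $a\in A$, which also settles a conjecture of Fang, He and Zhu. We obtain the optimal exponents for $AA+AA$ and for iterated products of $A+A$ as well.
\end{abstract}

\section{Introduction}

For finite sets $A$ and $B$ of numbers, write $A+B$ for the set of sums $a+b$ and $AB$ for the set of products $ab$, where $a\in A$ and $b\in B$. One form of the sum-product principle predicts that a set built from $A$ by using both operations is much larger than $A$. A basic example is
$$A(A+A)=\{a(b+c):a,b,c\in A\}.$$
Balog conjectured (see \cite{MRS}) that, for every $\epsilon>0$ and every finite $A\subset\R$,
\begin{equation}\label{balog}
|A(A+A)|\gg_\epsilon|A|^{2-\epsilon}.
\end{equation}
The multiplication table problem \cite{Ford} shows that $|A(A+A)|=o(|A|^2)$ when $A=\{1,\dots,n\}$, so the $\epsilon$ cannot be removed.

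The Szemer\'edi--Trotter theorem gives \eqref{balog} with exponent $3/2$ in place of $2$. Murphy, Roche-Newton and Shkredov \cite{MRS} were the first to pass this threshold, with exponent $\frac32+\frac1{178}$, and they later reached $\frac32+\frac5{242}$ in \cite{MRS2}. The best bound that we know of is due to Bloom \cite{Bloom}:
$$|A(A+A)|\gg_\epsilon|A|^{\frac32+\frac1{42}-\epsilon}.$$
Bounds of nearly quadratic size were known for some expressions with more variables, such as $A(A+A+A+A)$ \cite{MRS} and $(A+A)(A+A)$ \cite{RR,RN}.

Several neighbouring conjectures have recently turned out to be false. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} disproved the sum-product conjecture over $\R$. Roche-Newton, Schildkraut and Warren \cite{RSW} then found large real sets for which $AA+A$ has at most $|A|^{2-c}$ elements, and likewise for $A(A+1)$. The set $A(A+A)$ behaves differently. We show that \eqref{balog} is true, even for complex sets, in the form
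\begin{equation}\label{intro}
|A(A+A)|\geq|A|^2\exp\left(-O\left(\sqrt{\log|A|\log\log|A|}\right)\right).
\end{equation}

This is deduced from a statement about translates. Roughly, if $|B|=n$, then for all but $o(n)$ complex numbers $x$ the inequality
$$|A(B+x)|\geq|A|\,n^{1-o(1)}$$
holds simultaneously for \emph{every} set $A$ of at most $n^{O(1)}$ non-zero numbers. Because $A$ may depend on $x$, the statement also applies to $(B+x)(B+x)$ and to longer products.

The main tool is the product formula in a number field, and we use no incidence geometry. The strategy comes from OpenAI's proof of the weak pinned distance theorem \cite{OpenAI}. Three ideas are taken from that work: the product formula is read as an exact identity for the cells, at all places and scales, which contain a given pair of points; a combination of three such identities shows that every large subset is equidistributed among the well-populated cells; and the sparsely populated cells are controlled by viewing them as smaller instances of the problem. The theorem in \cite{OpenAI} concerns Euclidean distances, and its proof gives no rate of convergence. In our problem the multiplier $A$ is arbitrary and has no relation to the points being subtracted. We deal with this by localising $A$ in the height metric and then constructing a test function which detects $b$ from the product $a(b-c)$. Together with a regularisation of heights, this gives a direct induction and an explicit bound.

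\subsection*{Structure of this paper}

Section 2 lists the results, beginning with four lemmas about sets in a number field. These lemmas are proved in section 3. In section 4 we run the induction and prove \eqref{intro}. The applications to products of translates are derived in section 5.

\subsection*{Notation}

We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ when $X\leq cY$ for an absolute constant $c$. In particular, such constants never depend on a number field. Logarithms are natural unless a base is shown. We put $u^+=\max\{u,0\}$, $u^-=\max\{-u,0\}$ and $\log^+u=(\log u)^+$. The $k$-fold product set of $A$ is $A^{(k)}$.

Let $K$ be a number field. For a place $v$ of $K$, let $|\cdot|_v$ extend the ordinary or $p$-adic absolute value on $\Q$, and put $\lambda_v=[K_v:\Q_v]/[K:\Q]$. The archimedean weights $\lambda_v$ add up to $1$. The \emph{product formula} states that
$$\sum_v\lambda_v\log|x|_v=0\qquad(x\in K^*).$$
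Set $\delta_v=\log2$ if $v$ is archimedean and $\delta_v=0$ otherwise, so that $|x\pm y|_v\leq e^{\delta_v}\max\{|x|_v,|y|_v\}$. The \emph{height} of $x\in K$ is $h(x)=\sum_v\lambda_v\log^+|x|_v$. We will freely use the standard facts
$$h(xy)\leq h(x)+h(y),\qquad h(x\pm y)\leq h(x)+h(y)+\log2,$$
$$h(x)=h(1/x)=\frac12\sum_v\lambda_v\big|\log|x|_v\big|\qquad(x\neq0).$$
See \cite[Chapter 1]{BG} for this material.

\section{Statement of results}

\subsection{Preliminary Results -- Applications of the Product Formula}\label{prelim}

Fix a number field $K$ and an integer $N\geq16$. For a finite set $E\subset K^*$, define
$$M(E):=\min\left\{\frac{|AE|}{|A|}:A\subset K^*,\ 1\leq|A|\leq N\right\}.$$
This quantity is monotone in $E$ and is unchanged by dilating $E$. An \emph{$m$-pair} is a pair $(B,C)$ of disjoint subsets of $K$, each of size $m\geq1$. For an $m$-pair, let
$$\rho(B,C):=\frac1{m^2}\sum_{c\in C}M(B-c),\qquad
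D(B,C):=\frac1{m^3}\sum_{b,b'\in B}\sum_{c\in C}h\left(\frac{b-c}{b'-c}\right).$$
Then $1/m\leq\rho(B,C)\leq1$. Our aim is to show that $\rho$ is never very small. For $x\geq1$, let $\Lambda(x)$ be the infimum of $\rho(B,C)$ over all $m$-pairs with $m\leq x$, and put $\Lambda(x)=1$ for $x<1$. The function $\Lambda$ is positive and non-increasing.

The main lemma compares a pair with much smaller pairs.

\begin{lemma}\label{mainlemma}
Let $(B,C)$ be an $m$-pair, let $H\geq1$, and suppose that $h(x-x')\leq H$ for all $x,x'\in B\cup C$. Then, for $0<\eta\leq1/2$,
$$\rho(B,C)\gg\left(\frac{D(B,C)}{H\log N}\right)^4\min\{\eta,\Lambda(\eta m)\}.$$
\end{lemma}

To apply it, we need the average height $D(B,C)$ to be comparable to the maximum height $H$. The next two lemmas deal with very small heights and with very uneven heights. The first is a version of a result of Beukers and Zagier \cite{BZ}; we include a short proof, based on their idea of comparing inversion with complex conjugation.

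\begin{lemma}\label{smallheight}
Every $m$-pair with $m\geq3$ satisfies $D(B,C)\gg1$.
\end{lemma}

\begin{lemma}\label{gap}
Let $(B,C)$ be an $m$-pair and let $y\geq1$. Suppose that all elements of one of the two sets have height at most $y$, and all elements of the other have height at least $10m^2y$. Then $\rho(B,C)\gg1/\log N$.
\end{lemma}

These combine to give the required regularisation. An \emph{affine map} will mean a map $\phi(x)=\alpha x+\beta$ with $\alpha\in K^*$ and $\beta\in K$. Applying such a map to both $B$ and $C$ does not change $\rho(B,C)$.

\begin{lemma}\label{regular}
Let $(B,C)$ be an $n$-pair with $12\leq n\leq N$. Then either $\rho(B,C)\gg1/\log N$, or there are an affine map $\phi$, a number $H\geq1$, and an $m$-pair $(B',C')$ with $B'\subset\phi(B)$, $C'\subset\phi(C)$ and $m\geq n/4$, such that
$$h(x-x')\leq H\quad\text{for all }x,x'\in B'\cup C',\qquad D(B',C')\gg\frac H{\log N}.$$
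\end{lemma}

\subsection{Main Results}

Our most general result is the following.

\begin{theorem}\label{general}
There is an absolute constant $\kappa>0$ with the following property. Let $N\geq16$ be an integer and put
$$W(N):=\exp\left(\kappa\sqrt{\log N\log\log N}\right).$$
Let $B\subset\C$ be finite, and let $m$ be an integer with $2\leq m\leq\min\{|B|,N\}$. Then, for all but at most $m-1$ values $x\in\C$, the inequality
$$|A(B+x)\setminus\{0\}|\geq\frac{m|A|}{W(N)}$$
holds for every set $A\subset\C\setminus\{0\}$ with $|A|\leq N$.
\end{theorem}

The function $W(N)=N^{o(1)}$ keeps this meaning for the rest of the paper. Balog's conjecture is the case $A=B=C$ of the next theorem.

\begin{theorem}\label{main}
Let $A,B,C\subset\C$ be sets of size $n\geq16$. Then there is $c\in C$ such that
$$|A(B+C)|\geq|A(B+c)|\gg\frac{n^2}{W(n)}.$$
In particular, each of the sets
$$A(A+A),\qquad A(A-A),\qquad A(A+A+A),\qquad AA+AA$$
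has $\gg n^2/W(n)$ elements, as does $(A+x)(A+A)$ for every $x\in\C$.
\end{theorem}

Arithmetic progressions show that the exponent $2$ is optimal in each case. For comparison, the exponent $7239/4733$ was obtained for $A(A-A)$ in \cite{Bloom}, and $127/80$ for $AA+AA$ in \cite{RS}.

\subsection{Products of Additive Shifts}

It was shown in \cite{MRS} that $|A(A+a)|\gg|A|^{3/2}$ for at least half of the elements $a$ of a real set $A$, and Bloom \cite{Bloom} obtained the exponent $229/152$ for some $a\in A$. Fang, He and Zhu \cite{FHZ} proved that $|(A+a)(A+a)|\gg|A|^{5/3}$ for some $a\in A$. They conjectured that any set $X\subset\R$ with $|X|$ comparable to $|A|$ contains an $x$ with $|(A+x)(A+x)|\gg_\epsilon|A|^{2-\epsilon}$.

\begin{theorem}\label{translates}
Let $A\subset\C$ have size $n\geq16$, and let $2\leq m\leq n$ be an integer. Then, for all but at most $m-1$ values $x\in\C$,
$$\min\{|A(A+x)|,\,|(A+x)(A+x)|\}\gg\frac{mn}{W(n)}.$$
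\end{theorem}

Taking $m=\lceil n/\log n\rceil$, we see that both sets have size $n^{2-o(1)}$ for all but $o(n)$ shifts. This proves the conjecture from \cite{FHZ}. The number of exceptional shifts cannot be reduced by a power of $n$: for every $0<\alpha<1$, a construction in \cite{FHZ} has about $n^\alpha$ shifts $x$ with $|(A+x)(A+x)|\leq n^{2-c(1-\alpha)}$, where $c>0$ is absolute.

\subsection{Further results}

Balog, Roche-Newton and Zhelezov \cite{BRZ} showed that $(A-A)^{(3)}$ has superquadratic size. We determine the correct exponent for any number of factors.

\begin{theorem}\label{iterated}
Let $A\subset\C$ have size $n\geq16$, and let $k\geq2$ and $2\leq m\leq n$ be integers. Then, for all but at most $m-1$ values $x\in\C$,
$$|(A+x)^{(k)}|\geq\left(\frac m{W(n^k)}\right)^k.$$
In particular, for fixed $k$, both $(A+A)^{(k)}$ and $(A-A)^{(k)}$ have at least $n^{k-o(1)}$ elements.
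\end{theorem}

Again, arithmetic progressions show that the exponent $k$ is optimal.

\section{Proofs of Preliminary Results}

\subsection*{A measure on discs}

We first put the product formula into the form in which it will be used. This is the overlap identity of \cite{OpenAI}, with discs in place of the random nested grids used there.

For every place $v$ and every $s\in\R$ we define a measure $\omega_{v,s}$ on discs of radius $e^s$. If $v$ is non-archimedean, it is counting measure on the distinct sets $\{x\in K:|x-z|_v\leq e^s\}$, $z\in K$, which partition $K$. If $v$ is archimedean, embed $K$ in $\C$ by means of $v$, take the closed discs of radius $e^s$ in $\C$, and give their centres Lebesgue measure divided by $\pi e^{2s}$. In both cases,
\begin{equation}\label{onepoint}
\omega_{v,s}\{Q:x\in Q\}=1\qquad(x\in K).
\end{equation}
Each disc $Q$ carries its label $(v,s)$. The measure on the collection of all discs is defined by
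$$\int f(Q)\,dQ:=\sum_v\lambda_v\int_\R\int f(Q)\,d\omega_{v,s}(Q)\,ds.$$

For $x\neq y$, we have
\begin{equation}\label{twopoint}
\omega_{v,s}\{Q:x,y\in Q\}=\Prob\left(\log|x-y|_v+\zeta_v\leq s\right)
\end{equation}
for a certain random variable $\zeta_v$. Indeed, at a non-archimedean place we take $\zeta_v=0$. At an archimedean place we take $\Prob(\zeta_v\leq s)=\psi(e^{-s})$, where $\pi\psi(d)$ is the area common to two unit discs with centres at distance $d$. The function $\psi$ is continuous and non-increasing, satisfies $\psi(d)\geq1-d$, and vanishes for $d\geq2$. Hence $\E\zeta_v^+\leq1$ and $\E\zeta_v^-\leq\log 2<1$.

Let $I_-(x,y)$ be the measure of the discs with $s\leq0$ which contain both $x$ and $y$. Let $I_+(x,y)$ be the measure of the discs with $s>0$ which contain $x$ but not $y$. By \eqref{onepoint} and \eqref{twopoint},
\begin{equation}\label{Ipm}
I_\pm(x,y)=\sum_v\lambda_v\,\E\left(\log|x-y|_v+\zeta_v\right)^\pm\leq h(x-y)+1.
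\end{equation}
By the product formula, $I_+(x,y)-I_-(x,y)=\sum_v\lambda_v\E\zeta_v$, which does not depend on the pair. Using \eqref{onepoint} again, we conclude that
\begin{equation}\label{overlap}
\int\big(1_Q(x)1_Q(y)-1_Q(x')1_Q(y')\big)\,dQ=0\qquad(x\neq y,\ x'\neq y').
\end{equation}
This integral converges absolutely by \eqref{Ipm}, since the integrand vanishes unless $Q$ contains one of the two pairs and omits one of the four points.

\subsection*{Proof of Lemma \ref{mainlemma}}

Write $\rho=\rho(B,C)$ and $D=D(B,C)$, and put
$$R:=2H\log_2N,\qquad\xi:=\frac\rho{\min\{\eta,\Lambda(\eta m)\}}.$$
We must show that $\xi\gg(D/R)^4$. Note that $D\leq2H\leq R$. If $\eta m<2$, then $\rho\geq1/m>\eta/2$ and we are done, so assume that $\eta m\geq2$.

\paragraph{Step 1: multipliers of small height.}
We claim that for every $c\in C$ there is a set $A_c\subset K^*$ with $1\leq|A_c|\leq N$ such that
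$$h(a)\leq R\quad(a\in A_c),\qquad|A_c(B-c)|\leq2M(B-c)|A_c|.$$

We use the standard ball-growing argument (see for example \cite{Aw}) for the pseudometric $h(a/a')$. Start with a set $A$ attaining $M(B-c)$. Choose $a_0\in A$, and let $U_j$ consist of the elements of $A$ within distance $2Hj$ of $a_0$. The least $j\geq0$ with $|U_{j+1}|\leq2|U_j|$ satisfies $j\leq\log_2N$. Call $U_j$ a cluster, delete $U_{j+1}$ from $A$, and repeat until nothing is left.

The clusters contain at least half of the original set $A$, and elements of different clusters are at distance greater than $2H$. Since $a(b-c)=a'(b'-c)$ implies $h(a/a')\leq2H$, the sets $U(B-c)$ are disjoint as $U$ ranges over the clusters. Some cluster therefore has $|U(B-c)|\leq2M(B-c)|U|$. Dividing it by its centre $a_0$ gives $A_c$, which proves the claim.

Put $T_c:=A_c(B-c)$. Then
\begin{equation}\label{Tc}
h(t)\leq2R\quad(t\in T_c),\qquad\frac1{m^2}\sum_{c\in C}\frac{|T_c|}{|A_c|}\leq2\rho.
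\end{equation}

\paragraph{Step 2: equidistribution in heavy discs.}
For a non-empty finite set $F\subset K$, write $\nu_F(Q)=|F\cap Q|/|F|$. Call $Q$ \emph{heavy} if $\nu_C(Q)>\eta$, and \emph{light} otherwise. We omit $Q$ and $dQ$ from integrals when convenient.

Let $x,y\in B\cup C$. A heavy disc contains at least $\eta m/2$ points of $C\setminus\{x\}$. By \eqref{Ipm}, the heavy discs with $s\leq0$ which contain $x$ thus have measure at most $4H/\eta$. Adding $I_+(x,y)\leq 2H$ when $x\neq y$, we obtain
\begin{equation}\label{heavysep}
\int_\hv1_Q(x)(1-1_Q(y))\leq\frac{5R}\eta.
\end{equation}
A light disc omits at least half of $C$, so \eqref{Ipm} also gives
\begin{equation}\label{lightlarge}
\int_{\lt,\ s>0}1_Q(x)\leq4R.
\end{equation}

For non-empty $F\subset B$, define
$$\sigma(F):=\int_\lt\nu_F\nu_C,\qquad\sigma:=\sigma(B).$$
These are finite by \eqref{Ipm} and \eqref{lightlarge}. Suppose that $k=|F|\geq2$, and write $p=|F\cap Q|$ and $q=|C\cap Q|$. Consider the function
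\begin{align*}
P_F(Q)&:=\frac{p(p-1)}{k(k-1)}+\frac{q(q-1)}{m(m-1)}-\frac{2pq}{km}\\
&\phantom{:}=(\nu_F-\nu_C)^2-\frac{\nu_F(1-\nu_F)}{k-1}-\frac{\nu_C(1-\nu_C)}{m-1}.
\end{align*}
The three fractions in the first line come from averaging $1_Q(x)1_Q(y)$ over pairs of distinct points in $F\times F$, $C\times C$ and $F\times C$. Therefore $\int P_F=0$, by \eqref{overlap}. On heavy discs we use the second line and \eqref{heavysep}, to get
\begin{equation}\label{variance}
\int_\hv(\nu_F-\nu_C)^2+\int_\lt P_F\leq\frac{5R}\eta\left(\frac1{k-1}+\frac1{m-1}\right)\leq\frac{20R}{\eta k}.
\end{equation}

We draw two conclusions. First, since $P_F\geq-2\nu_F\nu_C$,
\begin{equation}\label{equi}
\int_\hv(\nu_F-\nu_C)^2\leq2\sigma(F)+\frac{20R}{\eta|F|}.
\end{equation}
This also holds for $F=\{b\}$, by \eqref{heavysep}, because $(\nu_F-\nu_C)^2$ is then at most the average of $|1_Q(b)-1_Q(c)|$ over $c\in C$.

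Second, take $F=B$. We have
$$m^2P_B\geq p(p-1)+q(q-1)-2pq\geq pq-4\min\{p,q\}^2.$$
The last inequality is clear if $pq=0$, and for $p\geq q\geq1$ the difference of its two sides is at least $(p-2q)^2$. So \eqref{variance} gives
\begin{equation}\label{balance}
\sigma\leq4\int_\lt\min\{\nu_B,\nu_C\}^2+\frac{20R}{\eta m}.
\end{equation}

\paragraph{Step 3: light discs are smaller instances of the problem.}
Let $w_{c,v}$ be twice the average of $\log^+|a|_v$ over $a\in A_c$. Then $\sum_v\lambda_vw_{c,v}\leq2R$, and the set
$$A_{c,v}:=\{a\in A_c:\log|a|_v\leq w_{c,v}\}$$
contains at least half of $A_c$.

Let $Q$ be a light disc with label $(v,s)$, and let $j=\min\{|B\cap Q|,|C\cap Q|\}$, so that $j\leq\eta m$. If $j\geq1$, then $Q$ contains a $j$-pair, and the definitions of $\Lambda$ and $M$ give
$$\Lambda(\eta m)j^2\leq\sum_{c\in C\cap Q}\frac{|A_{c,v}((B\cap Q)-c)|}{|A_{c,v}|}.$$
For $b,c\in Q$ we have $\log|b-c|_v\leq s+\delta_v$. Hence, for every light $Q$,
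$$\Lambda(\eta m)j^2\leq\sum_{c\in C}\frac2{|A_c|}\sum_{t\in T_c}1_Q(c)\,1\{s\geq\log|t|_v-w_{c,v}-\delta_v\}.$$
Now integrate over the light discs. For fixed $c$ and $t$, the integral of the product of indicators over $s>0$ is at most $4R$, by \eqref{lightlarge}. By \eqref{onepoint}, its integral over $s\leq0$ is at most
$$\sum_v\lambda_v\left(w_{c,v}+\delta_v-\log|t|_v\right)^+\leq2R+1+h(t)\leq5R.$$
It follows from \eqref{Tc} that $\int_\lt\min\{\nu_B,\nu_C\}^2\leq36R\rho/\Lambda(\eta m)$. Inserting this in \eqref{balance}, and recalling that $1/m\leq\rho$, we find that
\begin{equation}\label{sigma}
\sigma\ll R\xi.
\end{equation}

\paragraph{Step 4: a test function.}
Choose $c\in C$ uniformly at random. Given $c$, choose $a\in A_c$ and $b,b'\in B$ uniformly and independently. Put
$$t:=a(b-c),\qquad F:=\{\beta\in B:t/(\beta-c)\in A_c\}.$$
Conditionally on $(c,t)$, the element $b$ is uniform on $F$. Therefore $\E\sigma(F)=\sigma$, and
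$$\E\frac1{|F|}=\frac1m\sum_{c\in C}\frac{|T_c|}{m|A_c|}\leq2\rho.$$
Applying \eqref{equi} to both $F$ and $B$, and then \eqref{sigma}, we get
\begin{equation}\label{fibre}
\E\int_\hv(\nu_F-\nu_B)^2\ll\sigma+\frac{R\rho}\eta\ll R\xi.
\end{equation}
Thus, if $\xi$ is small, knowing $t$ tells us almost nothing about which discs contain $b$. On the other hand, when $b$ is unusually close to $c$ at some place, the product $t$ tends to be unusually small there. We now make this precise.

For each $c$ and $v$, put
$$r_{c,v}:=4\,\E_{a,\zeta_v}\big|\log|a|_v-\zeta_v\big|,$$
where $a$ is uniform on $A_c$ and independent of $\zeta_v$. Then $\sum_v\lambda_vr_{c,v}\leq4(2R+2)\leq16R$. Let $Y_{c,v}$ be a further independent random variable, uniform on $[-r_{c,v},r_{c,v}]$ (and zero if $r_{c,v}=0$). For fixed $c\in C$ and $t\in T_c$, and a disc $Q$ with label $(v,s)$, define
$$G_{c,t}(Q):=\Prob(\log|t|_v+Y_{c,v}\leq s)-\Prob(Y_{c,v}\leq s).$$
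Clearly $|G_{c,t}|\leq1$, and \eqref{onepoint} gives
\begin{equation}\label{Gnorm}
\int1_Q(c)\,G_{c,t}^2\leq\int1_Q(c)\,|G_{c,t}|=\sum_v\lambda_v\big|\log|t|_v\big|\leq4R.
\end{equation}
We will estimate the absolutely convergent expression
$$\Gamma:=\E\int1_Q(c)\big(1_Q(b)-\nu_B(Q)\big)G_{c,t}(Q)\,dQ$$
from above and from below.

The light discs contribute at most $\E\int_\lt1_Q(c)(1_Q(b)+\nu_B)=2\sigma$. For the heavy discs, condition on $(c,t)$ to replace $1_Q(b)$ by $\nu_F(Q)$, and apply the Cauchy--Schwarz inequality with \eqref{fibre} and \eqref{Gnorm}. Together with \eqref{sigma}, this shows that
\begin{equation}\label{upper}
\Gamma\ll R(\xi+\xi^{1/2}).
\end{equation}

For the lower bound, replace $\nu_B(Q)$ by $1_Q(b')$ and use the symmetry between $b$ and $b'$. With $t'=a(b'-c)$, we obtain
$$2\Gamma=\E\int1_Q(c)\big(1_Q(b)-1_Q(b')\big)\big(G_{c,t}(Q)-G_{c,t'}(Q)\big)\,dQ.$$
Fix $c,b,b',a$ and $v$. Write
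$$u=\log|b-c|_v,\qquad u'=\log|b'-c|_v,\qquad w=\log|a|_v,\qquad d_v=|u-u'|,$$
and suppose, by symmetry, that $u\leq u'$. By \eqref{twopoint}, the integral with respect to $\omega_{v,s}$ equals
$$\Prob(u+\zeta_v\leq s<u'+\zeta_v)\cdot\Prob(u+w+Y_{c,v}\leq s<u'+w+Y_{c,v}).$$
Integrating this over $s$ gives the expected length of the intersection of two intervals of length $d_v$, namely
\begin{equation}\label{intervals}
\E_{\zeta_v,Y_{c,v}}\big(d_v-|w-\zeta_v+Y_{c,v}|\big)^+.
\end{equation}

Next, average over $a$, which is independent of $(b,b')$ given $c$. Write $r=r_{c,v}$ and suppose that $r>0$. By Markov's inequality, $|w-\zeta_v|\leq r/2$ with probability at least $1/2$. In that event, the probability over $Y_{c,v}$ that $|w-\zeta_v+Y_{c,v}|\leq\frac12\min\{d_v,r\}$ is $\min\{d_v,r\}/(2r)$. The average of \eqref{intervals} is therefore at least
$$\frac12\cdot\frac{\min\{d_v,r\}}{2r}\cdot\frac{d_v}2\geq\frac{d_v^2}{8(d_v+r)}.$$
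If $r=0$, the average is $d_v$, and the last expression is still a lower bound (with $0/0=0$). Since $\sum_v\lambda_v\E d_v=2D$, another application of the Cauchy--Schwarz inequality gives
\begin{equation}\label{lower}
2\Gamma\geq\frac18\sum_v\lambda_v\,\E\frac{d_v^2}{d_v+r_{c,v}}\geq\frac{(2D)^2}{8(2D+16R)}\gg\frac{D^2}R.
\end{equation}

Comparing \eqref{upper} and \eqref{lower}, we have $(D/R)^2\ll\xi+\xi^{1/2}$. As $D\leq R$, it follows that $\xi\gg(D/R)^4$. \qed

\subsection*{Proof of Lemma \ref{smallheight}}

Take distinct $b_0,b_1,b_2\in B$ and distinct $c,c'\in C$. For $i=0,1,2$, put
$$x_i=\frac{b_i-c}{b_0-c},\qquad y_i=\frac{b_i-c'}{b_0-c'}.$$
The $3\times3$ determinant with rows $(1,x_i,y_i)$ vanishes, because $x_i$ and $y_i$ are affine functions of $b_i$. The determinant $\Delta$ with rows $(1,1/x_i,1/y_i)$ does not vanish, because a non-trivial linear combination of $1$, $1/(z-c)$ and $1/(z-c')$ has at most two zeros. Let
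$$\ell_v=\sum_{i=1}^2\Big(\big|\log|x_i|_v\big|+\big|\log|y_i|_v\big|\Big),\qquad\ell=\sum_v\lambda_v\ell_v.$$

The determinant $\Delta$ is a signed sum of six terms $1/z$, where $z=x_iy_j$ and $|\log|z|_v|\leq\ell_v$. At a non-archimedean place, this gives $|\Delta|_v\leq e^{\ell_v}$. At an archimedean place, work in the corresponding complex embedding and subtract from $\Delta$ the vanishing determinant with rows $(1,\overline{x_i},\overline{y_i})$. Since
$$|z^{-1}-\overline z|=2\sinh\big|\log|z|\big|\leq2\ell_ve^{\ell_v},$$
we get $|\Delta|_v\leq12\ell_ve^{\ell_v}$. The product formula and the concavity of the logarithm now give
$$0\leq\ell+\sum_{v\mid\infty}\lambda_v\log(12\ell_v)\leq\ell+\log(12\ell),$$
and so $\ell\gg1$.

Finally, choose the five points independently and uniformly from their respective sets. The expectation of $\ell$ is $8D(B,C)$, and the points are distinct with probability at least $\frac29\cdot\frac23$. \qed

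\subsection*{Proof of Lemma \ref{gap}}

A set $E\subset K^*$ is \emph{dissociated} if $\prod_{e\in E}e^{\epsilon_e}=1$ with $\epsilon_e\in\{0,\pm1\}$ forces every $\epsilon_e$ to be zero. Rudin's inequality (see \cite[\S5.7]{Rudin} and \cite[\S4.5]{TV}) states that a finite dissociated subset $E$ of a discrete abelian group satisfies $\|\widehat{1_E}\|_q\ll\sqrt{q|E|}$ for $q\geq2$, the norm being taken with respect to Haar probability measure on the dual group.

Let $E$ be dissociated and non-empty, let $1\leq|A|\leq N$, and put $q=\log N$ and $q'=q/(q-1)$. The inequalities of Cauchy--Schwarz and H\"older, together with Parseval's identity, give
$$\frac{|A|^2|E|^2}{|AE|}\leq\int|\widehat{1_A}|^2|\widehat{1_E}|^2\leq\|\widehat{1_A}\|_{2q'}^2\|\widehat{1_E}\|_{2q}^2\ll|A|^{1+1/q}q|E|.$$
Hence $M(E)\gg|E|/\log N$. It is therefore enough to show that, for at least half of the elements $c\in C$, the set $B-c$ has a dissociated subset of size at least $m/40$.

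For $x,x'\in K^*$, define
$$g_v(x,x')=\min\left\{\log^+|x|_v^{-1},\ \big|\log|x'|_v\big|\right\},\qquad g(x,x')=\sum_v\lambda_vg_v(x,x').$$
For distinct $b,b'\in B$ and any $c\in C$,
\begin{equation}\label{gv}
g_v(b-c,b'-c)\leq\big|\log|b-b'|_v\big|+\delta_v.
\end{equation}
To see this, suppose that the left side is $z>0$, so that $|b-c|_v\leq e^{-z}$. Either $|b'-c|_v\leq e^{-z}$, in which case $|b-b'|_v\leq e^{\delta_v-z}$, or $|b'-c|_v\geq e^z$, in which case $e^z\leq e^{\delta_v}\max\{|b-b'|_v,1\}$.

List the elements $b_1,\dots,b_m$ of $B$ in order of non-decreasing height, and let
$$Z(c):=\sum_{1\leq j<i\leq m}\frac{g(b_i-c,b_j-c)}{h(b_i-c)}.$$
The hypothesis implies that every denominator is at least $8m^2y$. We claim that
\begin{equation}\label{Zsum}
\sum_{c\in C}Z(c)\leq5m^2.
\end{equation}

If $B$ is the set of small height, then \eqref{gv} shows that every numerator is at most $2h(b_i-b_j)+\log2\leq7y$. So $Z(c)\leq1$ for each $c$, and \eqref{Zsum} follows.

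Suppose instead that $C$ is the set of small height, and fix $j<i$. At each place $v$, let $c_v$ be a point of $C$ nearest to $b_i$. For $c\neq c_v$ we have $|c-c_v|_v\leq e^{\delta_v}|b_i-c|_v$, and therefore
$$g_v(b_i-c,b_j-c)\leq\log^+|c-c_v|_v^{-1}+\delta_v.$$
Using \eqref{gv} for the remaining term $c=c_v$ and summing over the places, we get
\begin{align*}
\sum_{c\in C}g(b_i-c,b_j-c)&\leq2h(b_i-b_j)+\log2+\sum_{\substack{c,c'\in C\\c\neq c'}}\big(h(c-c')+\log2\big)\\
&\leq4h(b_i)+7m^2y\leq5h(b_i).
\end{align*}
Since $h(b_i-c)\geq h(b_i)/2$, each pair $j<i$ contributes at most $10$ to \eqref{Zsum}. This proves the claim.

At least half of the elements $c\in C$ thus satisfy $Z(c)\leq10m$. Fix one of them, and write $e_i=b_i-c$. Select each index independently with probability $1/20$, and then discard every selected $i$ for which
$$\sum_{j<i,\ j\text{ selected}}g(e_i,e_j)\geq h(e_i).$$
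By Markov's inequality, the expected number of surviving indices is at least $m/20-Z(c)/400\geq m/40$. Let $I$ be an outcome of at least this size.

For each $i\in I$, since $h(e_i)=\sum_v\lambda_v\log^+|e_i|_v^{-1}$, there is a place $v$ with
$$\sum_{j\in I,\ j<i}g_v(e_i,e_j)<\log^+|e_i|_v^{-1}.$$
Each minimum on the left must then be attained by its second entry, and so
$$\sum_{j\in I,\ j<i}\big|\log|e_j|_v\big|<\big|\log|e_i|_v\big|.$$
Consequently $i$ cannot be the largest index occurring in a relation among the $e_j$, $j\in I$, with exponents in $\{0,\pm1\}$. The set $\{e_i:i\in I\}$ is dissociated, as required. \qed

\subsection*{Proof of Lemma \ref{regular}}

For $y\in\{1,2,4,\dots\}$, let $f(y)$ be the largest integer for which there is an affine map $\phi$ such that $\phi(B)$ and $\phi(C)$ each contain at least $f(y)$ elements of height at most $y$. The function $f$ is non-decreasing, and is eventually equal to $n$. Let $y_0$ be least with $f(y_0)\geq n/4$, and let $y_1$ be the least power of two with $y_1\geq10n^2y_0$.

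Suppose first that $f(y_1)<n/2$, and take a map $\phi$ which attains $f(y_0)$. One of $\phi(B)$ and $\phi(C)$ has more than $n/2$ elements of height exceeding $y_1$, while the other has at least $n/4$ elements of height at most $y_0$. Lemma \ref{gap} applies to subsets of size $\lceil n/4\rceil$, and gives $\rho(B,C)\gg1/\log N$.

Now suppose that $f(y_1)\geq n/2$. If $y_0=1$, put $y=1$. Otherwise $f(y_1)-f(y_0/2)>n/4$, and the pigeonhole principle gives a power of two $y\in[y_0,y_1]$ such that
\begin{equation}\label{jump}
f(y)-f(y/2)\gg n/\log n.
\end{equation}
In either case, put $m=f(y)\geq n/4\geq3$, take a map $\phi$ which attains $f(y)$, and choose sets $B'\subset\phi(B)$ and $C'\subset\phi(C)$, each consisting of $m$ elements of height at most $y$. We may take $H=3y$. It remains to bound $D=D(B',C')$ from below. Lemma \ref{smallheight} gives $D\gg1$, which suffices if $y=1$.

Assume that $y>1$. For distinct $b_0,b_1\in B'$, consider the affine map $\tau(x)=(x-b_0)/(b_1-b_0)$. One of the sets $\tau(B')$ and $\tau(C')$ has at most $f(y/2)$ elements of height at most $y/2$. By \eqref{jump}, for uniformly random $b\in B'$ and $c\in C'$,
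$$\E\big[h(\tau(b))+h(\tau(c))\big]\gg y/\log n.$$
On the other hand, with $z=(b-c)/(b_0-c)$ and $z_1=(b_1-c)/(b_0-c)$, we have
$$\tau(b)=\frac{1-z}{1-z_1},\qquad\tau(c)=\frac1{1-z_1}.$$
Thus $h(\tau(b))+h(\tau(c))\leq h(z)+2h(z_1)+3\log2$. Averaging also over the distinct points $b_0,b_1$, we obtain $y/\log n\ll D+1\ll D$. \qed

\section{Proofs of Main Results}

\subsection*{Proof of Theorem \ref{general}}

We begin in a number field $K$, with the notation of section \ref{prelim}. Let $0<\eta\leq1/2$. We claim that, for a sufficiently small absolute constant $c_0\in(0,1)$ and $\theta:=c_0(\log N)^{-8}$, every $n$-pair with $n\leq N$ satisfies
$$\rho(B,C)\geq\theta\min\{\eta,\Lambda(\eta n)\}.$$
This is trivial for $n<12$, and it holds in the first alternative of Lemma \ref{regular}. In the second alternative, $\rho(B,C)\geq\rho(B',C')/16$, and the claim follows from Lemma \ref{mainlemma} because $\Lambda(\eta m)\geq\Lambda(\eta n)$.

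Taking the infimum over pairs, we arrive at the recursion
\begin{equation}\label{recursion}
\Lambda(x)\geq\theta\min\{\eta,\Lambda(\eta x)\}\qquad(1\leq x\leq N).
\end{equation}
Iterating until the argument falls below $1$ gives
$$\Lambda(N)\geq\eta\,\theta^{\,1+\log N/\log(1/\eta)}.$$
Choose $\eta=\exp(-\sqrt{\log N\log\log N})$, which is less than $1/2$ for $N\geq16$. Since $\log(1/\theta)\ll\log\log N$, we conclude that, for a sufficiently large absolute constant $\kappa$,
\begin{equation}\label{Lambda}
\Lambda(N)\geq\frac3{W(N)}
\end{equation}
in every number field.

We now pass to complex sets. Suppose that the theorem fails. Then there are distinct $x_1,\dots,x_m\in\C$ and non-empty sets $A_i\subset\C\setminus\{0\}$ of size at most $N$ with
$$|A_i(B+x_i)\setminus\{0\}|<\frac{m|A_i|}{W(N)}.$$
Put $n=\lfloor m/2\rfloor\geq m/3$ and $C=\{-x_1,\dots,-x_n\}$. As $|B|\geq2n$, we can choose $B'\subset B\setminus C$ with $|B'|=n$. Let
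$$X=\{0\}\cup B'\cup C\cup A_1\cup\dots\cup A_n,$$
and let $\mathcal R\subset\C$ be the $\Q$-algebra generated by $X$ and the inverses of all non-zero differences of elements of $X$. By the Nullstellensatz, the quotient of $\mathcal R$ by a maximal ideal is a number field $K$.

The quotient map is injective on $X$, since it sends units to units. It therefore takes $(B',C)$ to an $n$-pair, and takes each $A_i$ with $i\leq n$ to a subset of $K^*$ of the same size. It cannot increase the size of $A_i(B'+x_i)$, which is a subset of $A_i(B+x_i)\setminus\{0\}$. The image pair thus has
$$\rho<\frac1{n^2}\cdot n\cdot\frac m{W(N)}\leq\frac3{W(N)},$$
contradicting \eqref{Lambda}. \qed

\subsection*{Proof of Theorem \ref{main}}

Apply Theorem \ref{general} to $B$ with $m=N=n$. There are at most $n-1$ exceptional values, so some $c\in C$ is not exceptional. Taking $A\setminus\{0\}$ as the multiplier gives
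$$|A(B+c)|\geq\frac{n(n-1)}{W(n)}.$$
The bounds for $A(A+A)$, $A(A-A)$ and $A(A+A+A)$ follow by taking $B=A$ and letting $C$ be $A$, $-A$ and a translate $A+a$ with $a\in A$, respectively. The bound for $AA+AA$ follows from the inclusion $A(A+A)\subset AA+AA$. For $(A+x)(A+A)$, use the triple $(A+x,A,A)$. \qed

\section{Proofs of Results on Products of Translates}

\subsection*{Proof of Theorem \ref{translates}}

Apply Theorem \ref{general} with $B=A$ and $N=n$. For a non-exceptional $x$, its conclusion holds for all multipliers at once. We use the two multipliers $A\setminus\{0\}$ and $(A+x)\setminus\{0\}$, each of which has at least $n-1$ elements. \qed

\subsection*{Proof of Theorem \ref{iterated}}

Apply Theorem \ref{general} with $B=A$ and $N=n^k$, and let $x$ be non-exceptional. Define $P_0=\{1\}$ and $P_{j+1}=P_j(A+x)\setminus\{0\}$. For $0\leq j<k$ we have $|P_j|\leq N$, and hence
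$$|P_{j+1}|\geq\frac m{W(n^k)}|P_j|.$$
Since $P_k\subset(A+x)^{(k)}$, the first assertion follows. For the second, take $m=n$ and choose a non-exceptional $x$ in $A$, or in $-A$. \qed

\section*{Concluding remarks -- the size of the error term}

We have determined the exponent for $A(A+A)$, but not the exact order of growth. Arithmetic progressions only force the loss of a power of $\log|A|$, and we do not know whether
$$|A(A+A)|\gg\frac{|A|^2}{(\log|A|)^{O(1)}}$$
always holds. Our larger loss comes from \eqref{recursion}, where a power of $\log N$ is paid at each of about $\sqrt{\log N/\log\log N}$ steps. In particular, Theorem \ref{main} does not recover the logarithmic precision of the bounds for $A(A+A+A+A)$ and $(A+A)(A+A)$ in \cite{MRS,RR,RN}.

Some restriction on $|A|$ in Theorem \ref{general} is necessary. For any given $x$, a sufficiently large box in the multiplicative group generated by $(B+x)\setminus\{0\}$ is almost invariant under multiplication by that set.

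\end{document}
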